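\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\oke}{\omega_{\mathrm{KE}}}
\newcommand{\hke}{h_{\mathrm{KE}}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\centerline{\bf SMOOTH CONVERGENCE OF TSUJI'S ITERATION}
\centerline{\bf ON VARIETIES OF GENERAL TYPE}

\bigskip\bigskip
\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.} \ We prove that on every smooth projective variety of general type, Tsuji's iteration converges to the K\"ahler-Einstein metric in $C^\infty$ on compact subsets of the ample locus. When the canonical bundle is ample we find the leading terms of the error. We also show that the Hermitian metrics converge uniformly on the whole ample locus if and only if the canonical divisor of the canonical model is Cartier.

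\section{Introduction}

By the theorems of Aubin \cite{A} and Yau \cite{Y}, a compact K\"ahler manifold with ample canonical bundle carries a K\"ahler-Einstein metric. A variety of general type carries a singular one \cite{EGZ}, \cite{BEGZ}. Tsuji \cite{Ts} proposed to recover these metrics from a sequence of pluricanonical Bergman kernels, each serving as the weight for the next. He identified an upper limit of the normalized sequence with the K\"ahler-Einstein volume form, and he treated varieties of general type in a similarly weak sense, using an auxiliary ample line bundle.

Song and Weinkove \cite{SW} proved that when the canonical bundle is ample, the Hermitian metrics converge uniformly with error $O(m^{-1}\log m)$. For surfaces of general type and orbifolds with isolated singularities, they modified the iteration and obtained almost everywhere convergence of a double limit. Berndtsson \cite{Bn} gave another approach to uniform convergence. Dang and T\^o \cite{DT} extended it to complete manifolds of bounded geometry, and obtained the error $O(m^{-1})$ with a different normalization. Cao, Guenancia and P\u aun \cite{CGP} proved weak convergence to singular twisted K\"ahler-Einstein metrics.

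These results concern potentials. As far as we know, the K\"ahler metrics produced by the iteration were only known to converge as currents, even for ample canonical bundle. The difficulty is that the expansion of the Bergman kernel requires bounds on the derivatives of the weight, and these are exactly what is missing. In this paper we prove such bounds, for all varieties of general type and without modifying the iteration.

Let $X$ be a smooth projective variety of general type of dimension $n$. Put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $d\lambda=\prod_i\frac{\sqrt{-1}}{2\pi}dz^i\wedge d\bar z^i$. We write possibly singular Hermitian metrics on $K_X^m$ as $e^{-\Phi}$ and call $\Phi$ a weight. In coordinates we use the frame $(dz^1\wedge\dots\wedge dz^n)^m$. Let $\Omega\subset X$ be the ample locus of $K_X$, that is, the complement of the augmented base locus. It is a Zariski open subset of both $X$ and the canonical model $Y$, which exists by \cite{BCHM}. By \cite{EGZ}, \cite{BEGZ}, there is a plurisubharmonic (psh) weight $\phi$ on $K_X$ with minimal singularities, smooth on $\Omega$, such that
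\begin{equation}\label{KE}
\det(\phi_{i\bar j})=e^{\phi}\ \text{ on }\Omega,\qquad \int_Xe^\phi d\lambda=V:=\lim_{m\to\infty}m^{-n}\dim H^0(X,K_X^m).
\end{equation}
We set $\hke=e^{-\phi}$ and $\oke=dd^c\phi$.

A weight $\Phi$ on $K_X^m$ defines a norm on $H^0(X,K_X^{m+1})$ and a Bergman kernel:
$$\|s\|^2_\Phi=\int_X|s|^2e^{-\Phi}d\lambda,\qquad B(\Phi)=\sup_{\|s\|_\Phi\le1}|s|^2=\sum_i|s_i|^2 .$$
Here $(s_i)$ is an orthonormal basis of the sections of finite norm. Starting from a metric $h_{m_0}=e^{-\phi_{m_0}}$ on $K_X^{m_0}$, Tsuji's iteration, normalized as in \cite{SW}, is
$$\phi_{m+1}=\log B(\phi_m)-\log\kappa_m,\qquad \kappa_m=\frac{(m+n+1)!}{(m+1)!}.$$
Write $h_m=e^{-\phi_m}$ and $\omega_m=\frac1m dd^c\phi_m$. Throughout, we assume that $m_0\ge m_*$, for an integer $m_*$ depending only on $X$, and that $h_{m_0}$ is measurable with $0<h_{m_0}\le C\hke^{m_0}$. Any continuous metric is allowed. If $K_X$ is ample, it is enough for $K_X^m$ to be globally generated for all $m>m_0$, since we can then restart at a later step.

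\begin{mainthm}\label{thm1}
Let $X$ be a smooth projective variety of general type. Then $h_m^{1/m}\to\hke$ and $\omega_m\to\oke$ in $C^\infty$ on compact subsets of $\Omega$. In particular, if $K_X$ is ample, the convergence holds in $C^\infty(X)$.
\end{mainthm}

Suppose next that $K_X$ is ample. Let $\Delta=\phi^{i\bar j}\partial_i\partial_{\bar j}$, let $\lambda_1$ be the first positive eigenvalue of $-\Delta$, and let $\Rm$ be the curvature tensor of $\oke$. Let $F_1$ be the orthogonal projection of $\frac1{24}|\Rm|^2$ to $\ker(\Delta+1)$. Let $G\perp\ker(\Delta+1)$ solve $(\Delta+1)G=F_1-\frac1{24}|\Rm|^2$.

\begin{mainthm}\label{thm2}
Let $K_X$ be ample. There are $\delta>0$, a dimensional constant $c_n$, and functions $f_\lambda\in\ker(\Delta+\lambda)$ depending on $h_{m_0}$, such that in every $C^k$ norm
$$\log\frac{\hke^m}{h_m}=-\frac{n(n+2)}2\log m+\sum_{0\le\lambda\le1}\frac{f_\lambda}{m^{\lambda}}+\frac{F_1\log m+G+c_n}{m}+O(m^{-1-\delta}).$$
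Thus $\omega_m-\oke$ is $O(m^{-1-\lambda_1})$ if $\lambda_1<1$, $O(m^{-2}\log m)$ if $\lambda_1=1$, and $O(m^{-2})$ if $\lambda_1>1$. It is not $o(m^{-2})$ unless $|\Rm|$ is constant.
\end{mainthm}

The first term shows that the rate in \cite{SW} is always attained. Our last result decides when uniform convergence persists up to the boundary of $\Omega$.

\begin{mainthm}\label{thm3}
Let $X$ be a smooth projective variety of general type. Then $h_m^{1/m}/\hke\to1$ uniformly on $\Omega$ if and only if $K_Y$ is Cartier.
\end{mainthm}

The condition holds for all surfaces of general type and all smooth minimal models. It also holds for resolutions of Gorenstein orbifolds with ample canonical bundle, whether or not the singularities are isolated. We make two remarks.

\begin{enumerate}
\item Song and Weinkove asked whether the iteration can be regarded as a discrete geometric flow. Equation (\ref{flow}) below shows that it is a discretization of the normalized K\"ahler-Ricci flow in the time $t=\log m$, with an error that tends to zero together with all its derivatives. For Donaldson's iteration, a relation of this kind was established by Berman \cite{Bm}.
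\item We obtain no rate of convergence when $K_X$ is not ample.
\end{enumerate}

Section 2 contains the facts about peak sections that we need. In section 3 we prove locally uniform convergence on $\Omega$, along the lines of \cite{Ts}. The main step is the $C^{2,\beta}$ estimate of section 4, which is a version for Bergman kernels of Savin's small perturbation theorem \cite{Sa}, \cite{W}. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in sections 5, 6 and 7 respectively.

\section{Peak sections}

We write $D_R(x)$ for a Euclidean ball and $D_R=D_R(0)$. We will often use that
\begin{equation}\label{mono}
\Phi\ge\Psi+c\quad\text{implies}\quad B(\Phi)\ge e^cB(\Psi).
\end{equation}
We also use H\"ormander's estimate in the following form \cite{De}. Let $\Psi$ be a psh weight on $K_X^m$. Let $w$ be a $\bar\partial$-closed $K_X^m$-valued $(n,1)$-form, compactly supported in a chart where $dd^c\Psi\ge c\,dd^c|z|^2$. Then $w=\bar\partial g$ with $\|g\|_\Psi^2\le c^{-1}\int|w|^2e^{-\Psi}$.

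The first two lemmas are standard (cf.\ \cite{Ti2}). Their constants do not depend on $m$.

\begin{lemma}\label{ext}
There are $R_0$ and $C$ depending only on $n$ with the following property. Let $\Psi$ be a psh weight on $K_X^m$ with $dd^c\Psi\ge\frac12dd^c|z|^2$ on a coordinate ball $D_R$, $R\ge R_0$. For every holomorphic section $f$ of $K_X^{m+1}$ on $D_R$ there is a global section $s$ with $s(0)=f(0)$ and
$$\|s-\chi f\|^2_\Psi\le C\int_{D_R\setminus D_{R/2}}|f|^2e^{-\Psi}d\lambda .$$
Here $0\le\chi\le1$ is a cut-off function supported in $D_R$ and equal to $1$ on $D_{R/2}$.
\end{lemma}

\begin{proof}
Take $\chi=\eta(|z|/R)$ for a fixed function $\eta$, and let $\xi=n\,\eta(2|z|/R_0)\log(4|z|^2/R_0^2)$. Then $\xi\le0$, and $\xi$ is supported in $D_{R_0/2}$. For $R_0$ large, $dd^c\xi\ge-\frac14dd^c|z|^2$. Solve $\bar\partial g=\bar\partial(\chi f)$ with the weight $\Psi+\xi$. We may assume that the right side of the estimate is finite. Then $g(0)=0$, since $e^{-\xi}$ is not integrable at $0$. Put $s=\chi f-g$.
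\end{proof}

\begin{lemma}\label{OT}
Given a K\"ahler form $\omega_0$ on $X$, there are an integer $N$ and $c>0$ such that $B(\Psi)\,d\lambda\ge c\,t^ne^\Psi\omega_0^n$ whenever $dd^c\Psi\ge t\omega_0$ and $t\ge N$.
\end{lemma}

\begin{proof}
Center a chart from a fixed finite atlas at the given point. Dilate it by a factor comparable to $\sqrt t$, so that $dd^c\Psi\ge dd^c|z|^2$ on $D_{R_0}$. If $\Psi(0)>-\infty$, the Ohsawa-Takegoshi theorem \cite{OT} gives $f$ with $f(0)=1$ and $\int_{D_{R_0}}|f|^2e^{-\Psi}d\lambda\le Ce^{-\Psi(0)}$. Now apply Lemma \ref{ext}.
\end{proof}

Let $d\gamma=e^{-|\zeta|^2}d\lambda$, a probability measure on $\C^n$. Let $\Pi$ be the orthogonal projection of $L^2(\gamma)$ onto the holomorphic functions. For real $u\in L^\infty(\C^n)$ of norm at most a small $\ep_n$, put
$$k_u=\sum_{j\ge0}\big(\Pi(1-e^{-u})\big)^j1,\qquad \F(u)=\log k_u(0),$$
so that $\Pi(e^{-u}k_u)=1$. The series also converges for small complex $u$. Hence $\F$ is a smooth function on this ball of $L^\infty$, each of its derivatives is bounded, and
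$$\F(0)=0,\qquad D\F(0)u=\int u\,d\gamma .$$
Functions defined on $D_R$ are extended by zero.

\begin{lemma}\label{loc}
Let $\Psi$ be a psh weight on $K_X^m$ and let $A\in GL_n(\C)$. Suppose that in some chart
$$\Psi(x+A\zeta)=|\zeta|^2+\re p(\zeta)+u(\zeta)\qquad\text{for }|\zeta|<R,$$
where $p$ is holomorphic, $\|u\|_{C^2(D_R)}\le\ep_n$ and $R$ is large. Then, with constants depending only on $n$,
$$\log B(\Psi)(x)=\re p(0)-\log|\det A|^2+\F(u)+O(e^{-cR}).$$
\end{lemma}

\begin{proof}
After changing the coordinates and the frame, we may assume $x=0$, $A=I$ and $p=0$. The kernel $e^{z\bar w}$ of $\Pi$ satisfies $|e^{z\bar w}|e^{-|z|^2/2-|w|^2/2}=e^{-|z-w|^2/2}$. By Schur's test, $\Pi$ is bounded on $L^2(e^{2|\zeta|}\gamma)$. So for $\ep_n$ small,
\begin{equation}\label{decay}
\int|k_u|^2e^{2|\zeta|}d\gamma\le C .
\end{equation}
Also $\int|k_u|^2e^{-u}d\gamma=k_u(0)\in[\frac12,2]$. Lemma \ref{ext} with $f=k_u$ now gives $B(\Psi)(0)\ge k_u(0)-Ce^{-cR}$.

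Conversely, let $\|s\|_\Psi\le1$ and put $f=s1_{D_R}$. We have $\Pi f(z)=\int f(z+\zeta)e^{-\zeta\cdot\bar z}d\gamma(\zeta)$. For $|z|<R/2$, use the mean value property on $|\zeta|<R/2$ and the Cauchy-Schwarz inequality elsewhere. This gives $|\Pi f-f|(z)\,e^{-|z|^2/2}\le Ce^{-cR^2}$. Therefore $\|(\Pi f-f)e^{-|\zeta|}\|_{L^2(\gamma)}\le Ce^{-cR}$, and by (\ref{decay}),
$$\gamma(D_R)|s(0)|=|\langle\Pi f,1\rangle|=|\langle\Pi f,e^{-u}k_u\rangle|\le|\langle f,e^{-u}k_u\rangle|+Ce^{-cR}\le k_u(0)^{1/2}+Ce^{-cR}.\qedhere$$
\end{proof}

\section{Convergence of the potentials}

There are an ample line bundle $L$ and an integer $l$ such that the base locus of $K_X^l\otimes L^{-1}$ is $X\setminus\Omega$. Hence $K_X$ has a weight $\psi$ which is smooth on $\Omega$, tends to $-\infty$ along $X\setminus\Omega$, and satisfies $dd^c\psi\ge\omega_0$ for some K\"ahler form $\omega_0$. Subtracting a constant, we may assume $\psi\le\phi$. We take $m_*\ge N$, with $N$ as in Lemma \ref{OT}, and put $\phi^\eta=(1-\eta)\phi+\eta\psi$.

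\begin{proposition}\label{C0}
For each $0<\eta<\frac12$ and all large $m$, we have $\phi_m\ge m\phi^\eta-4n\eta m$ on $X$. Moreover $\phi_m/m\to\phi$ uniformly on compact subsets of $\Omega$.
\end{proposition}

\begin{proof}
Let $\Psi_m=N\psi+(m-N)\phi$. Since $e^\phi d\lambda\le C\omega_0^n$, Lemma \ref{OT} gives $B(\Psi_m)\ge ce^{\Psi_{m+1}}$. By (\ref{mono}) and induction, $\phi_m\ge\Psi_m-C_m$ for all $m\ge m_0$. In particular $\phi_m-m\phi^\eta$ is bounded below for each $m\ge N/\eta$.

We claim that for large $m$,
\begin{equation}\label{sub}
B(m\phi^\eta)\ge\kappa_m\,e^{(m+1)\phi^\eta-3n\eta}\quad\text{on }X .
\end{equation}
Lemma \ref{OT} gives $B(m\phi^\eta)\,d\lambda\ge c(\eta m)^ne^{m\phi^\eta}\omega_0^n$. Since $\phi^\eta\to-\infty$ along $X\setminus\Omega$, this proves (\ref{sub}) outside a compact subset of $\Omega$ that does not depend on $m$. On that compact set, Taylor's formula and Lemma \ref{loc} with $R=\log m$ give
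$$B(m\phi^\eta)=(1+o(1))\,m^ne^{m\phi^\eta}\det(\phi^\eta_{i\bar j}).$$
As $\det(\phi^\eta_{i\bar j})\ge(1-\eta)^ne^{\phi}\ge e^{\phi^\eta-2n\eta}$, the claim follows. Applying (\ref{mono}) and (\ref{sub}) inductively proves the first assertion.

For the upper bound we use Tsuji's integral inequality. Let $I_m=\int_Xe^{\phi_m/m}d\lambda$. By H\"older's inequality,
$$I_{m+1}^{m+1}\le I_m^m\int_Xe^{\phi_{m+1}-\phi_m}d\lambda\le I_m^m\,\frac{\dim H^0(X,K_X^{m+1})}{\kappa_m}.$$
So $\limsup I_m\le V$. Together with the lower bound and (\ref{KE}), this shows that $e^{\phi_m/m}\to e^\phi$ in $L^1$. The functions $e^{\phi_m/m}$ are locally psh and $\phi$ is continuous on $\Omega$. The mean value inequality therefore gives the locally uniform upper bound.
\end{proof}

\section{The second order estimate}

Put $\alpha=\frac34$ and $\beta=\frac12$, and let $g_m$ be the complex Hessian of $\phi_m$. This section is devoted to the following estimate.

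\begin{proposition}\label{C2}
Let $F$ be a closed ball in a coordinate chart of $\Omega$. For $m$ large, on $F$ we have $g_m\ge C^{-1}m$, $|D^2\phi_m|\le Cm$, and $|D^j\phi_m|\le C_jm^{1+j/2}$ for all $j$. Moreover, for $x,y\in F$ and $m/2\le k\le2m$,
\begin{equation}\label{holder}
|D^2\phi_k(y)-D^2\phi_m(x)|\le Cm\big(|x-y|+|k/m-1|^{1/2}\big)^\beta .
\end{equation}
\end{proposition}

We begin by rescaling. Let $\rho>0$ be small and let $x_0\in F$; all estimates will be uniform in $x_0$. Choose affine coordinates $z$ centered at $x_0$ with $\oke(x_0)=\rho^2dd^c|z|^2$. Put $\hbar=(\rho^2m)^{-1}$ and $\ell=\log(1/\hbar)$. For $t=i\hbar\in(-1,1)$, $i\in\mathbb Z$, define
$$v(z,t)=\hbar\big(\phi_{m+i}(z)+c_i\big),\qquad c_0=0,\quad c_{i+1}-c_i=\log(\hbar^n\kappa_{m+i}).$$
The iteration becomes
\begin{equation}\label{scheme}
e^{v(\cdot,t+\hbar)/\hbar}=\hbar^nB\big(v(\cdot,t)/\hbar\big).
\end{equation}
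By Proposition \ref{C0}, as $m\to\infty$ with $\rho$ fixed, $v-v_\infty\to0$ uniformly for $|z|\le4$, where
$$v_\infty=(\rho^{-2}+t)\phi+n\int_0^t\log(\rho^{-2}+s)\,ds .$$
This function solves $\partial_tv_\infty=\log\det (v_\infty)_{i\bar j}$.

A \emph{model} is a function $q(z,t)=q(z,0)+t\log\det a$, where $q(z,0)$ is a real polynomial of degree at most two with complex Hessian $a>0$. By Taylor's formula there is a model $q_0$ with $a=I$ such that
\begin{equation}\label{start}
|v-q_0|\le C\rho+o(1)\qquad\text{for }|z|\le4,\ |t|<1,\ \text{as }m\to\infty .
\end{equation}

We also need a local lower bound for (\ref{scheme}). Let $k=m+i$ and $\Psi=k\phi^\eta-4n\eta k+c_i$, with $\eta\ll\rho^2$. For $m$ large, Proposition \ref{C0} shows that $\Psi\le v/\hbar$ on $X$ and $\Psi\ge v/\hbar-1/(10\hbar)$ on $D_4$. Also $dd^c\Psi\ge(2\hbar)^{-1}dd^c|z|^2$ on $D_4$. Let $|x|<1$, and apply Lemma \ref{ext} to $\Psi$ in the coordinates $\zeta=(z-x)/\sqrt\hbar$. For every entire function $f(\zeta)$ we get
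\begin{equation}\label{lower}
|f(0)|\,e^{-v(x,t+\hbar)/2\hbar}\le\Big(\int_{|z-x|<2}|f|^2e^{-v/\hbar}\Big)^{\frac12}+Ce^{\frac1{20\hbar}}\Big(\int_{1<|z-x|<2}|f|^2e^{-v/\hbar}\Big)^{\frac12},
\end{equation}
where the integrals are taken at time $t$ with respect to $d\lambda(\zeta)$.

Let $Q_r=\{|z|<r,\ |t|<r^2\}$, with $t$ always restricted to the time grid.

\begin{lemma}\label{flat}
There is $\theta\in(0,\frac14)$ such that the following holds for all sufficiently small $\ep$ and $\rho$, and all $m\ge m(\ep,\rho)$. Let $\hbar^{1/2}\ell^2\le r\le1$. Let $q$ be a model with $|a-I|\le\sqrt\ep$ such that $|v-q|\le\ep r^{2+\alpha}$ on $Q_r$ and
\begin{equation}\label{tail}
|v-q|\le\sqrt\ep\,\max(r,|z|)^2\qquad\text{for }|z|\le4,\ |t|<r^2 .
\end{equation}
Then there is a model $q'$ with $|v-q'|\le\ep(\theta r)^{2+\alpha}$ on $Q_{\theta r}$.
\end{lemma}

\begin{proof}
We will choose $\theta=\theta(n)$ in Step 4. If the lemma fails, there is a sequence of counterexamples with $\ep\to0$, in which $m$ is so large that $\hbar\le\ep$ and (\ref{lower}) holds. We suppress the index of the sequence, and $o(\cdot)$ refers to it. Put
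$$\mu=\ep r^\alpha,\qquad\tau=\hbar/r^2,\qquad W(y,s)=\frac{(v-q)(ry,r^2s)}{\mu r^2},\quad s\in\tau\mathbb Z .$$
Then $|W|\le1$ on $Q_1$ and $(v-q)/\hbar=\mu W/\tau$. We have $a\to I$, $\hbar^2\le\mu\to0$ and $\hbar\le\tau\le\ell^{-4}$. In particular, errors of size $O(\hbar^\infty)$, meaning $O(\hbar^j)$ for all $j$, are $o(\mu\tau)$. In this proof $\Delta=\sum\partial_i\partial_{\bar i}$. We regard $a$ as a Hermitian form and put $d\gamma_a=\det a\,e^{-a(\zeta)}d\lambda$.

\medskip\noindent
\emph{Step 1. Two inequalities.} Let $(x,s)\in Q_{1/2}$. The first inequality is
\begin{equation}\label{A}
W(x,s+\tau)\le\int(W1_{D_1})(x+\sqrt\tau\zeta,s)\,d\gamma_a(\zeta)+o(\tau).
\end{equation}
To prove it, write $q(rx+\sqrt\hbar\zeta,r^2s)/\hbar=a(\zeta)+2\re p(\zeta)$ with $p$ holomorphic. The set $\{a(\zeta)<\ell^2\}$ has $\gamma_a$-measure $Z=1-O(\hbar^\infty)$. Let $\gamma'$ be the normalized restriction of $\gamma_a$ to this set. For any section $f$, Jensen's inequality and the mean value inequality for $\log|fe^{-p}|^2$ give
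$$\|f\|^2_{v/\hbar}\ge\frac{\hbar^nZ}{\det a}\int|fe^{-p}|^2e^{-\mu W/\tau}d\gamma'\ge\frac{\hbar^nZ}{\det a}\,|fe^{-p}|^2\big|_{\zeta=0}\,\exp\Big(-\frac\mu\tau\int W\,d\gamma'\Big).$$
With (\ref{scheme}) this proves (\ref{A}).

For the second inequality, fix $\delta>0$. Let $P$ be a real polynomial of degree at most two, whose coefficients stay bounded along the sequence. Suppose that $W(\cdot,s)\ge P$ on $D_\delta(x)$. We claim that, with $c=c(n)>0$,
\begin{equation}\label{B}
\frac{W(x,s+\tau)-P(x)}\tau\ge\Delta P+c\int_{|\zeta|<1}\min\Big\{\frac1\mu,\frac{(W-P)(x+\sqrt\tau\zeta,s)}\tau\Big\}d\lambda-o(1).
\end{equation}
Let $b=a+\mu(P_{i\bar j})$ and $y=x+\sqrt\tau\zeta$. Write $q/\hbar+\mu P/\tau=b(\zeta)+2\re p(\zeta)$ and apply (\ref{lower}) at the point $rx$ with $f=e^p$. The integrand is $e^{-b(\zeta)-\mu(W-P)/\tau}$.

Where $|y-x|\ge\delta$, (\ref{tail}) gives $\mu|W-P|\le o(1)|y-x|^2$, so the integrand is at most $e^{-|\zeta|^2/2}$. Since $|\zeta|\ge\delta\ell^2$ there, this region contributes $O(\hbar^\infty)$. So does the last term of (\ref{lower}), in which $|\zeta|\ge\hbar^{-1/2}$. On the remaining region $W\ge P$, and we use $e^{-\xi}\le1-\frac12\min(1,\xi)$ for $\xi\ge0$. Thus
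$$\frac{e^{-\mu(W(x,s+\tau)-P(x))/\tau}}{\det a}\le\frac1{\det b}\Big(1-c\int_{|\zeta|<1}\min\Big\{1,\frac{\mu(W-P)}\tau\Big\}d\lambda\Big)+O(\hbar^\infty).$$
Take logarithms and divide by $\mu$. Since $\log(\det b/\det a)=\mu\Delta P+o(\mu)$, we obtain (\ref{B}). The error terms in (\ref{A}) and (\ref{B}) are uniform in $x$ and $s$, and in $P$ ranging over a bounded set.

\medskip\noindent
\emph{Step 2. A measure estimate.} Fix $(y_0,s_0)$ with $|y_0|<\frac12$ and $|s_0|<\frac14$. Let $N_\delta=\{|y-y_0|<\delta,\ |s-s_0|<\delta\}$ and
$$d=\lim_{\delta\to0}\ \limsup\ \operatorname{osc}_{N_\delta}W .$$
In this step and the next we show that $d=0$. Let $0<\eta<1$. We can choose $\delta$ with $N_{4\delta}\subset Q_{1/2}$, a subsequence, and points $(y_1,s_1)$, $(y_2,s_2)$ tending to $(y_0,s_0)$, such that after subtracting a bounded constant from $W$,
$$0\le W\le d+\eta\ \text{ on }N_{4\delta},\qquad W(y_1,s_1)\le\eta,\qquad W(y_2,s_2)\ge d-\eta .$$
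Choose $\sigma$ tending to a positive limit, with $\sigma^2\in\tau\mathbb Z$ and $\sigma\le\eta\delta/10$. Put $s'=s_1-\sigma^2$ and
$$E_s=\{y\in D_{4\sigma}(y_1):\ W(y,s)\le4\eta\}.$$
We claim that, far enough along the sequence,
\begin{equation}\label{meas}
\sum_{s'\le s<s_1}\tau\,|E_s|\ge c\,\sigma^{2n+2}.
\end{equation}
In Steps 2 and 3 the constants $c$ and $C$ depend only on $n$. The argument is a discrete Alexandrov-Bakelman-Pucci estimate, in the spirit of \cite{Sa}, \cite{CS}.

Let $M=\eta/\sigma^2$. For $\xi\in D_\sigma(y_1)$ and $s'\le s\le s_1$, define
\begin{align*}
H(\xi,s)&=\min_{|y-y_0|\le3\delta}\big(W(y,s)+M|y-\xi|^2\big)-3M(s-s'),\\
\underline H(\xi,s)&=\min\Big(0,\ \min_{s'\le\tilde s\le s}H(\xi,\tilde s)\Big).
\end{align*}
Then $\underline H(\xi,s')=0$, $\underline H(\xi,s_1)\le-\eta$ and $\underline H\ge-3\eta$. Call $(\xi,s)$ a \emph{drop} if $J:=\underline H(\xi,s)-\underline H(\xi,s+\tau)>0$.

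At a drop, $H(\xi,s+\tau)=\underline H(\xi,s+\tau)<0$. Let $x$ be a point attaining the minimum in $H(\xi,s+\tau)$, which we call a contact point. Then $|x-\xi|<2\sigma$. The polynomial
$$P_\xi(y)=\underline H(\xi,s)+3M(s-s')-M|y-\xi|^2\le3\eta$$
lies below $W(\cdot,s)$ on $D_\delta(x)$, and $W(x,s+\tau)-P_\xi(x)=3M\tau-J$. So (\ref{B}) gives
$$\frac J\tau+c\int_{|\zeta|<1}\min\Big\{\frac1\mu,\frac{(W-P_\xi)(x+\sqrt\tau\zeta,s)}\tau\Big\}d\lambda\le(n+4)M .$$
This has two consequences. First, $J\le(n+4)M\tau$, so every $\xi$ has at least $\sigma^2/((n+4)\tau)$ drops. Second, since $1/\mu\to\infty$, we have $0\le W(\cdot,s)-P_\xi\le CM\tau$ on nine tenths of the ball $D_{\sqrt\tau}(x)$. This part of the ball lies in $E_s$.

Fix $s$. Suppose that two drops $(\xi,s)$ and $(\xi',s)$ have contact points within distance $c\sqrt\tau$. Then $|P_\xi-P_{\xi'}|\le CM\tau$ on at least half of a ball of radius $\sqrt\tau$. But $P_\xi-P_{\xi'}$ is affine with gradient $2M(\xi-\xi')$, so $|\xi-\xi'|\le C\sqrt\tau$. Divide $\C^n$ into cubes of diameter $c\sqrt\tau$. Each cube containing a contact point accounts for a set of $\xi$ of measure at most $C\tau^n$. It also has a subset of $E_s$ of measure $c\tau^n$ within distance $\sqrt\tau$. These subsets have bounded overlap, so
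$$|E_s|\ge c\,|\{\xi:(\xi,s)\text{ is a drop}\}|.$$
Summing over $s$ proves (\ref{meas}).

\medskip\noindent
\emph{Step 3. Equicontinuity.} By (\ref{meas}) there is a time $s$ with $c\sigma^2\le s_1-s\le\sigma^2$ and $|E_s|\ge c\sigma^{2n}$. Consider the random walk starting at $y_2$ with $(s_2-s)/\tau$ independent steps $\sqrt\tau\zeta$, where $\zeta$ has law $\gamma_a$. Its endpoint is Gaussian with variance comparable to $\sigma^2$, so it lies in $E_s$ with probability at least $c_1=c_1(n)>0$. By Kolmogorov's inequality, the walk leaves $D_\delta(y_2)$ with probability at most $C\sigma^2/\delta^2\le C\eta$. Iterate (\ref{A}) along the walk, stopping if it leaves this ball. We get
$$d-\eta\le W(y_2,s_2)\le(1-c_1)d+C\eta+o(1).$$
Since $\eta$ is arbitrary, $d=0$.

\medskip\noindent
\emph{Step 4. The limit.} By Step 3 and the proof of the Arzel\`a-Ascoli theorem, a subsequence of $W$ converges locally uniformly on $\{|y|<\frac12,\ |s|<\frac14\}$ to a continuous function $W_\infty$ with $|W_\infty|\le1$.

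This limit is a viscosity solution of $\partial_sW_\infty=\Delta W_\infty$, by the usual argument for monotone schemes \cite{BS}. Indeed, suppose that $P(y)+bs$, with $P$ quadratic and $b\in\mathbb R$, touches $W_\infty$ strictly from below at the center of the top of a small closed cylinder. Then the minimum of $W-P-bs$ on the cylinder is attained at a nearby point $(x,s+\tau)$. Applying (\ref{B}) to $P$ plus a constant gives $b\ge\Delta P-o(1)$. For touching from above we use (\ref{A}) in the same way.

So $W_\infty$ is a smooth solution of the heat equation. Hence there is a quadratic polynomial $P$ with $|W_\infty-P-s\Delta P|\le C(n)\theta^3$ on $Q_\theta$, for all $\theta<\frac14$. Fix $\theta$ with $C(n)\theta^3\le\frac12\theta^{2+\alpha}$. Let $q'$ be the model with $q'(z,0)=q(z,0)+\mu r^2P(z/r)$. Its time coefficient is $\log\det a+\mu\Delta P+o(\mu)$. Thus $|v-q'|\le\mu r^2\theta^{2+\alpha}$ on $Q_{\theta r}$ far along the sequence, which is a contradiction.
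\end{proof}

\begin{proof}[Proof of Proposition \ref{C2}]
Fix $\ep$ small. By (\ref{start}), we can fix $\rho$ so that $|v-q_0|\le\ep$ for $|z|\le4$ and $|t|<1$ when $m$ is large. Let $r_j=\theta^j$. Suppose that models $q_0,\dots,q_j$ have been found with $|v-q_i|\le\ep r_i^{2+\alpha}$ on $Q_{r_i}$. Comparing $q_i$ and $q_{i+1}$ on $D_{r_{i+1}}$ at time $0$ gives
$$|a_{i+1}-a_i|\le C\ep r_i^\alpha,\qquad|q_{i+1}-q_i|\le C\ep r_i^\alpha\big(r_i+|z|+|t|^{1/2}\big)^2,$$
with $C=C(n)$. Summing, we find $|a_j-I|\le C\ep$ and
$$|v-q_j|\le C\ep\big(r_j+|z|+|t|^{1/2}\big)^{2+\alpha}\qquad\text{for }|z|\le4,\ |t|<1 .$$
If $\ep$ is small, the hypotheses of Lemma \ref{flat} therefore hold for $q_j$. We can continue until $r_j<\hbar^{1/2}\ell^2$.

We now return to the original coordinates. For each $x\in F$ and large $m$, we have found a quadratic polynomial $q_{m,x}$, with bounded coefficients and complex Hessian bounded below, such that
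\begin{equation}\label{camp}
|\phi_k(z)-c_{k}'-mq_{m,x}(z)|\le Cm\big(|z-x|+|k/m-1|^{1/2}+m^{-1/2}\log^2m\big)^{2+\alpha}
\end{equation}
for $z$ near $x$ and $k/m$ near $1$. Here the $c_k'$ are constants depending on $m$ and $x$, with $c'_m=0$.

Put $z=x+\zeta/\sqrt m$ and $u=\phi_m-mq_{m,x}$. Then $u=O(m^{-\alpha/2}\log^6m)$ for $|\zeta|\le1$. Write $mq_{m,x}=a(\zeta)+2\re p(\zeta)$, where $a$ is a bounded Hermitian form. The function $e^{a+u}=e^{\phi_m}|e^{-p}|^2$ is the squared norm of a vector-valued holomorphic function, and it is bounded above and away from zero. By Cauchy's estimates, $u$ is bounded in every $C^j(D_{1/2})$ in the variable $\zeta$. Interpolation then gives $\|u\|_{C^3(D_{1/2})}\le Cm^{-\beta/2}$. This proves the pointwise bounds of the proposition, and also
$$|D^2(\phi_m-mq_{m,x})(x)|\le Cm^{1-\beta/2},\qquad|D^3\phi_m(x)|\le Cm^{1+(1-\beta)/2}.$$

It remains to prove (\ref{holder}) when $\delta=|x-y|+|k/m-1|^{1/2}$ is small. If $\delta<m^{-1/2}$, then $k=m$ and we use the bound on $D^3\phi_m$. Otherwise, compare the estimates (\ref{camp}) centered at $(x,m)$ and at $(y,k)$, on a ball of radius $\delta+m^{-1/2}\log^2m$. This gives $|D^2(mq_{m,x}-kq_{k,y})|\le Cm\delta^\beta$, and (\ref{holder}) follows.
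\end{proof}

\section{Smooth convergence}

In this section we prove Theorem \ref{thm1}. Fix a coordinate ball $U\Subset\Omega$; all estimates are on compact subsets of $U$. We write $\lesssim$ for an inequality that holds up to a factor $C_\ep m^\ep$ for every $\ep>0$. We use the standard interpolation inequalities for H\"older norms. They imply the following fact: if $|f_m|\lesssim m^{a}$ and $\|f_m\|_{C^j}\lesssim m^b$ for all $j$, with $b$ independent of $j$, then $\|f_m\|_{C^j}\lesssim m^a$ for all $j$.

\begin{lemma}\label{almost}
For every $j$ we have $\|\phi_m/m\|_{C^j}\lesssim1$.
\end{lemma}

\begin{proof}
For real $s\ge0$, let $e(s)$ be the infimum of those $a\ge0$ such that $\|\phi_m/m\|_{C^s(F)}=O(m^a)$ for all closed balls $F\subset U$. The function $e$ is nondecreasing, and it is convex by interpolation. By Proposition \ref{C2}, $e(2+\beta)=0$ and $\Theta=\lim_{s\to\infty}e(s)/s\le\frac12$. By convexity it is enough to show that $\Theta=0$.

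Suppose that $\Theta>0$. Choose $\sigma<\Theta$ with $(2+\beta)\sigma>2\Theta$, and an integer $b$ with $e(b)>\sigma b$. Put $E=e(b+2)-\beta\sigma$. If $b=b_1+\dots+b_p$ with $p\ge2$ and all $b_i\ge1$, convexity gives
\begin{equation}\label{prod}
\sum_ie(b_i+2)\le\frac{b-p\beta}{b-\beta}\,e(b+2)\le E .
\end{equation}

We first differentiate the iteration. Let $k$ be comparable to $m$, and fix $x$. Choose $A$ with $g_k(x)(A\zeta)=|\zeta|^2$, so that $\|A\|\le Ck^{-1/2}$. Let $R=\log^2k$. For $|y-x|\le k^{-1/2}$ and $|\zeta|<R$, set
$$u_y(\zeta)=\phi_k(y+A\zeta)-\phi_k(y)-D\phi_k(y)A\zeta-\tfrac12D^2\phi_k(x)(A\zeta,A\zeta).$$
By (\ref{holder}), $\|u_y\|_{C^2}\lesssim m^{-\beta/2}$. So Lemma \ref{loc} gives
\begin{equation}\label{local}
\phi_{k+1}(y)=\phi_k(y)+\log\det g_k(x)-\log\kappa_k+\F(u_y)+O(m^{-\infty}).
\end{equation}
Every $y$-derivative of the explicit terms is bounded by a power of $m$. By interpolation, all derivatives of the remainder at $x$ are therefore $O(m^{-\infty})$. For a multi-index $\nu\ne0$, Taylor's formula gives $\|\partial_y^\nu u_y\|_\infty\lesssim m^{e(|\nu|+2)}$.

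Let $|\nu|=b$ and apply $\partial_y^\nu$ to (\ref{local}) at $y=x$. The terms involving $D^p\F$ with $p\ge2$ are $\lesssim m^E$, by (\ref{prod}). Since $\sigma<\frac12$, replacing $D\F(u_x)$ by $D\F(0)$ also costs $\lesssim m^E$.

Fix a closed ball $F\subset U$ and a cut-off function $\chi$ supported in $U$ and equal to $1$ near $F$. Put $w_k=\partial^\nu(\chi\phi_k)$. In the notation $\gamma_a$ of section 4, we have shown that near $F$,
\begin{equation}\label{lin}
|w_{k+1}(x)-(\gamma_{g_k(x)}*w_k)(x)|\lesssim m^E .
\end{equation}

Next we freeze the coefficients. Let $x_0\in F$, $\Gamma=\gamma_{g_m(x_0)}$ and $J=\lfloor m^{1-2\sigma}\rfloor$. Suppose that $m-J\le k<m$ and $|x-x_0|\le m^{-\sigma}\log m$. By (\ref{holder}), $|g_k(x)-g_m(x_0)|\lesssim m^{1-\beta\sigma}$. Both $\Gamma$ and $\gamma_{g_k(x)}$ are centered probability measures, so
$$|(\Gamma-\gamma_{g_k(x)})*w_k|(x)\lesssim m^{-1-\beta\sigma}\|D^2w_k\|_\infty\lesssim m^E .$$
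Hence $r_k=w_{k+1}-\Gamma*w_k$ satisfies $|r_k|\lesssim m^E$ for $|x-x_0|\le m^{-\sigma}\log m$. It is bounded by a power of $m$ everywhere. Now
$$w_m=\Gamma^{*J}*w_{m-J}+\sum_{i=0}^{J-1}\Gamma^{*i}*r_{m-1-i}.$$
For $i\le J$, the Gaussian $\Gamma^{*i}$ has mass $O(m^{-\infty})$ outside the ball of radius $m^{-\sigma}\log m$. In the first term we move $\partial^\nu$ onto $\Gamma^{*J}$, whose variance is comparable to $m^{-2\sigma}$. This gives $|w_m(x_0)|\lesssim m^{1+\sigma b}+m^{1-2\sigma+E}$. Therefore
$$e(b)\le\max\{\sigma b,\ e(b+2)-(2+\beta)\sigma\}.$$
By convexity $e(b+2)\le e(b)+2\Theta$. So both terms on the right are less than $e(b)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Put $\varphi_m=\phi_m/m$. By Lemma \ref{almost}, the function $u_x$ in (\ref{local}) satisfies $\|u_x\|_\infty\lesssim m^{-1/2}$. Taking $k=m$ and $y=x$, we obtain
\begin{equation}\label{flow}
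(m+1)(\varphi_{m+1}-\varphi_m)=\log\det(\varphi_m)_{i\bar j}-\varphi_m+E_m,\qquad|E_m|\lesssim m^{-1/2}.
\end{equation}
The same lemma gives $\|E_m\|_{C^j}\lesssim m$ for all $j$, and hence $\|E_m\|_{C^j}\lesssim m^{-1/2}$. It follows that in every $C^j$ norm, the first differences of the sequence $\varphi_m$ are $\lesssim m^{-1}$ and the second differences are $\lesssim m^{-3/2}$.

Interpolate $\varphi_m$ linearly to real $m$, mollify in $m$ at unit scale, and put $t=\log m$. The resulting smooth function $\varphi$ satisfies
$$\partial_t\varphi=\log\det\varphi_{i\bar j}-\varphi+\tilde E,\qquad\|\tilde E\|_{C^j}\lesssim m^{-1/2},\quad\|\partial_t\tilde E\|_{C^j}\lesssim m^{1/2}.$$
So every spatial derivative of $\tilde E$ is bounded in the parabolic H\"older space $C^{\beta,\beta/2}$. By Proposition \ref{C2}, $D^2\varphi$ is bounded in this space as well, and $(\varphi_{i\bar j})$ is uniformly positive. Differentiate the equation in space and apply the interior Schauder estimates \cite{Kr} repeatedly, on time intervals of length one. This bounds all spatial derivatives of $\varphi$, uniformly in $t$. Since $\|\varphi-\varphi_m\|_{C^j}\lesssim m^{-1}$ at integer $m$, the sequence $\varphi_m$ is bounded in $C^\infty_{\rm loc}(\Omega)$. It converges to $\phi$ by Proposition \ref{C0}.
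\end{proof}

\section{The ample case}

Assume that $K_X$ is ample. Theorem \ref{thm1} allows us to apply the Bergman kernel expansion to the weights $\phi_m/m$. We use it in the following form \cite{DLM}. If $\varphi$ ranges over a $C^\infty$-bounded set of weights on $K_X$ with $dd^c\varphi\ge c\,\oke$, then, uniformly in every $C^k$ norm,
\begin{equation}\label{TYZ}
\log B(m\varphi)=m\varphi+n\log m+\log\det\varphi_{i\bar j}+\frac{b_1(\varphi)}m+\frac{b_2(\varphi)}{m^2}+O(m^{-3}).
\end{equation}
The $b_j$ are universal polynomials in the curvature of $dd^c\varphi$ and its covariant derivatives.

\begin{proof}[Proof of Theorem \ref{thm2}]
The function $B(m\phi)e^{-(m+1)\phi}$ is the Bergman density of $(K_X^{m+1},\hke^{m+1})$ for the metric $\oke$, whose scalar curvature is $-n$. By Lu's formulas \cite{L}, it equals
$$(m+1)^n\Big(1-\frac n{2(m+1)}+\frac{|\Rm|^2+3n^2-4n}{24(m+1)^2}+O(m^{-3})\Big).$$
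Hence, with $F=\frac1{24}|\Rm|^2-c_n$ for a dimensional constant $c_n$,
\begin{equation}\label{Lu}
\log B(m\phi)-\log\kappa_m=(m+1)\phi-\frac{n(n+2)}2\tau_m+\frac F{m^2}+O(m^{-3}),
\end{equation}
where $\tau_m=\log(1+1/m)$.

Put $w_m=\phi_m-m\phi+\frac{n(n+2)}2\log m$. By (\ref{mono}) and (\ref{Lu}), $\|w_{m+1}\|_\infty\le\|w_m\|_\infty+Cm^{-2}$, so $w_m$ is bounded. By Theorem \ref{thm1} and interpolation, $\|w_m\|_{C^k}\lesssim1$ for all $k$. Let $w_m^\circ$ be $w_m$ minus its average. Apply (\ref{TYZ}) to $\phi_m/m$ and to $\phi$, subtract, and use (\ref{Lu}). This gives $w_{m+1}=w_m+m^{-1}\Delta w_m+m^{-2}F$ up to an error, and so
\begin{equation}\label{rec}
w_{m+1}=e^{\tau_m\Delta}w_m+m^{-2}F+r_m .
\end{equation}
In Sobolev norms, for each $k$ there is $k'$ with
$$\|r_m\|_{H^k}\le Cm^{-3}+Cm^{-2}\big(\|w_m^\circ\|_{H^{k'}}+\|w^\circ_m\|^2_{H^{k'}}\big).$$
On functions of average zero, $e^{t\Delta}$ has norm $e^{-\lambda_1t}$ in each $H^k$. Iterating (\ref{rec}) gives
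$$\|w_m^\circ\|_{H^k}\lesssim m^{-\lambda_1}+\sum_{j<m}(j/m)^{\lambda_1}j^{-2}.$$
So $\|w_m^\circ\|_{H^k}=O(m^{-\delta})$, and hence $\|r_m\|_{H^k}=O(m^{-2-\delta})$, for some $0<\delta<1$ independent of $k$. We take $\delta$ so small that $-\Delta$ has no eigenvalue in $(1,1+\delta]$.

By the definition of $G$, the function $\tilde w_m=(F_1\log m+G+c_n)/m$ satisfies (\ref{rec}) with remainder $O(m^{-3}\log m)$. Therefore $z_m=w_m-\tilde w_m$ satisfies
$$z_{m+1}=e^{\tau_m\Delta}z_m+O(m^{-2-\delta}).$$
Let $z_m^\lambda$ be the component of $z_m$ in $\ker(\Delta+\lambda)$, for $\lambda\le1$. The increments of $m^\lambda z_m^\lambda$ are $O(m^{\lambda-2-\delta})$, so $z_m^\lambda=m^{-\lambda}f_\lambda+O(m^{-1-\delta})$ for some $f_\lambda$. Let $\lambda_+>1+\delta$ be the first eigenvalue above $1$. The remaining part of $z_m$ is bounded by
$$Cm^{-\lambda_+}+C\sum_{j<m}(j/m)^{\lambda_+}j^{-2-\delta}=O(m^{-1-\delta}).$$
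This proves the expansion, and the rates follow from $\omega_m-\oke=\frac1mdd^cw_m$.

Finally, if $\omega_m-\oke=o(m^{-2})$, then $F_1=0$ and $G+f_1$ is constant. In that case $|\Rm|^2=-24(\Delta+1)(G+f_1)$ is constant.
\end{proof}

\section{Uniform convergence on the canonical model}

Put $V_m=H^0(X,K_X^m)=H^0(Y,mK_Y)$. The integrals in the iteration may be taken over $\Omega$, so we can work on $Y$. We use two known results. First, $\phi$ is a continuous psh weight on the $\mathbb Q$-line bundle $K_Y$; see \cite{EGZ} together with \cite{CGZ}, or \cite{CC}. Second, a continuous psh weight on an ample line bundle over $Y$ is a uniform limit of Fubini-Study weights \cite[Theorem 7.1]{BE}.

Assume for now that $K_Y$ is Cartier. Increase $m_*$ so that $mK_Y$ is globally generated for $m\ge m_*$. Then $\phi_m$ is a continuous weight on $mK_Y$ for each $m>m_0$.

Fix $0<\eta<\frac12$. Since $\sum|s_a|^2=\sup_{|c|=1}|\sum c_as_a|^2$, the second result gives finitely many $s_a\in V_l$ such that $\psi=\frac1l\max_a\log|s_a|^2$ satisfies $|\psi-\phi|\le\eta$. In this section $\psi$ denotes this weight, and constants may depend on it. Multiply powers of the $s_a$ by generators of $V_{m_*},\dots,V_{m_*+l-1}$. For each $i\ge m_*$ this yields nonzero sections $\sigma_{i,1},\dots,\sigma_{i,p}\in V_i$ with
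\begin{equation}\label{gen}
c\,e^{i\psi}\le\max_a|\sigma_{i,a}|^2\le e^{i\psi},
\end{equation}
where $p$ and $c$ do not depend on $i$. Multiplication by these sections shows that for any weight $\Psi$,
\begin{equation}\label{super}
B(\Psi+i\psi)\ge c\,e^{i\psi}B(\Psi).
\end{equation}

We need a barrier near $Y\setminus\Omega$. The next lemma is a finite-dimensional analogue of Ko\l odziej's estimate \cite{Ko}, in which the dimension of a space of sections takes the place of capacity. The auxiliary equation in its proof is a variant of Donaldson's $\nu$-balancing condition \cite{D}; compare also the auxiliary equations in \cite{GPT}.

\begin{lemma}\label{barrier}
Given $A>0$, there is an open set $U\supset Y\setminus\Omega$ with the following property. For all large $k$ there is a measurable weight $\Psi$ on $(k-1)K_Y$ such that
$$-\eta k\le\Psi-(k-1)\psi\le0\ \text{ on }Y,\qquad B(\Psi)\ge Ak^ne^{\Psi+\psi}\ \text{ on }U .$$
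\end{lemma}

\begin{proof}
Let $d\mu=e^\psi d\lambda$. Since $Y$ has canonical singularities, this measure has bounded density on a resolution. For $s\in V_j$ write $|s|^2_\psi=|s|^2e^{-j\psi}$. By John's ellipsoid theorem there is a Hermitian form $H_0$ on $V_k$ with
$$\mu(Y)\sup|s|_\psi^2\le H_0(s)\le Ck^n\sup|s|_\psi^2 .$$
For a positive Hermitian form $H$ on $V_k$, put $\rho_H=\sup_{H(s)=1}|s|_\psi^2$ and
$$(TH)(s)=H_0(s)+Ak^n\int_U\frac{|s|_\psi^2}{\rho_H}\,d\mu .$$
The map $T$ preserves order. We claim that if $\mu(U)$ is small and $k$ is large, then
\begin{equation}\label{apriori}
H_0\le H\le TH\quad\text{implies}\quad H\le e^{\eta k/2}H_0 .
\end{equation}
Given this, the forms $T^jH_0$ increase to a fixed point $H\le e^{\eta k/2}H_0$. Define
$$e^{-\Psi}=e^{-(k-1)\psi}\big(1+Ak^n1_U/\rho_H\big).$$
Then $\|s\|_\Psi^2\le H(s)$, so $B(\Psi)\ge\rho_He^{k\psi}$. On $U$ this is at least $Ak^ne^{\Psi+\psi}$. By (\ref{gen}), $\rho_H\ge ck^{-n}e^{-\eta k/2}$, which gives the lower bound for $\Psi$.

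We now prove (\ref{apriori}). The constants below may depend on $A$, but not on $U$ or $k$. Choose a basis $(s_i)$ which is orthonormal for $H$ and orthogonal for $H_0$. Write $H_0(s_i)=e^{-t_i}$, and let $d(t)=\#\{i:t_i>t\}$. We have $\sum_{t_i>t}|s_i|_\psi^2\le e^{-t}\rho_{H_0}\le Ce^{-t}$. Summing the inequality $H(s_i)\le(TH)(s_i)$ over these indices gives, for $t\ge1$,
\begin{equation}\label{count}
d(t)\le2Ak^n\int_U\min\{1,\ Ce^{-t}/\rho_H\}\,d\mu .
\end{equation}

Suppose that $d(t)<\dim V_j$, where $m_*\le j\le k-m_*$. The span of the $s_i$ with $t_i\le t$ has codimension $d(t)$. So for each $a$ there is $f_a\in V_j$ with $\sup|f_a|_\psi=1$ such that $f_a\sigma_{k-j,a}$ lies in this span. On the span we have $H\le e^tH_0$. Hence by (\ref{gen}),
$$\rho_H\ge ck^{-n}e^{-t}\min_a|f_a|_\psi^2 .$$
Apply Tian's uniform integrability theorem \cite{Ti1} on a resolution to the functions $\frac1j\log|f_a|_\psi^2$, which have supremum zero. It gives $\int_Y|f_a|_\psi^{-2\alpha_0/j}d\mu\le C$ for a fixed $\alpha_0\in(0,1]$. So (\ref{count}) yields
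$$d(t')\le Ck^n\big(Ck^ne^{t-t'}\big)^{\alpha_0/j}\qquad\text{for }t'\ge t .$$
We have $\dim V_j\ge c_1j^n$ for $j\ge m_*$. Let $j=2^\nu m_*$ and
$$t'=t+C\log k+Cj\log(Ck/j),$$
with $C$ large. We conclude that $d(t')<\dim V_{j/2}$ if $\nu\ge1$, and $d(t')=0$ if $\nu=0$.

Given a small $\delta>0$, choose $U$ with $2A\mu(U)<c_1(\delta/2)^n$. By (\ref{count}), we can start this process at $t=1$ with some $j\in(\delta k/2,\delta k]$. Summing the increments gives
$$\max_it_i\le C\log^2k+C\delta\log(C/\delta)\,k .$$
This is at most $\eta k/2$ if $\delta$ is small and $k$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose that $K_Y$ is Cartier. On a resolution of $Y$, the psh weights $\phi_m/m$ converge to $\phi$ locally uniformly on a Zariski open set, and hence in $L^1$. As $\phi$ is continuous, Hartogs' lemma gives $\limsup_m\sup_Y(\phi_m/m-\phi)\le0$.

For the lower bound, take $A=3\cdot5^n/c$ with $c$ as in (\ref{super}). Let $U$ and $\Psi$ be given by Lemma \ref{barrier}. For $2k\le m\le4k$, put $\Phi_m=\Psi+(m-k+1)\psi$. Since $\kappa_m\le(5k)^n$, (\ref{super}) gives $B(\Phi_m)\ge3\kappa_me^{\Phi_{m+1}}$ on $U$.

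Let $S_m=\sup_Y(\Phi_m-\phi_m)$. By (\ref{mono}), $\Phi_{m+1}-\phi_{m+1}\le S_m-1$ on $U$. On the compact set $Y\setminus U\subset\Omega$, Proposition \ref{C0} gives $\Phi_{m+1}-\phi_{m+1}\le5\eta k$ for $k$ large. Thus $S_{m+1}\le\max\{S_m-1,\,5\eta k\}$.

The finite numbers $d_m=\sup_Y(m\psi-\phi_m)$ satisfy $S_m\le d_m\le S_m+\eta k$. Hence
$$d_m\le\max\{d_{2k}-(m-2k),\ 5\eta k\}+\eta k\qquad\text{for }2k\le m\le4k .$$
In particular $d_{4k}\le\max\{d_{2k}-k,\,6\eta k\}$. Letting $k$ run through the powers of two, we find that $d_{2k}\le3\eta k$ from some point on. Then $d_m\le3\eta m$ for all large $m$, so $\phi_m/m\ge\phi-4\eta$. Since $\eta$ is arbitrary, the convergence is uniform.

Conversely, suppose that the convergence is uniform, so that $\phi_m-m\phi$ is bounded for all large $m$. Let $y\in Y$, and choose $r$ with $rK_Y$ Cartier. The weight $r\phi$ is locally bounded on $rK_Y$. So for each large $m$, some $s\in V_m$ has the property that $s^r$ generates $rmK_Y$ at $y$. The divisor of $s$ then avoids $y$, and $mK_Y$ is Cartier at $y$. Applying this to two consecutive values of $m$ shows that $K_Y$ is Cartier.
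\end{proof}

\begin{remark}
Passing to a subsequence need not restore uniform convergence. Let $Y$ be a canonical model with a point of type $\frac19(1,4,7)$, which is canonical by the Reid-Tai criterion. For example, start from a projective threefold with only this singularity, and take a double cover branched along a general sufficiently ample divisor.

In the orbifold chart, a section of $mK_Y$ is $f\,(dz^1\wedge dz^2\wedge dz^3)^m$, where every monomial of $f$ has degree divisible by $3$. Moreover $f(0)=0$ unless $3$ divides $m$. If all the sections used at step $m$ vanish at $0$, then $e^{-\phi_m}\ge c|z|^{-6}$, which is not integrable in $\C^3$. So all the sections used at step $m+1$ vanish at $0$ as well. Thus $\phi_m-m\phi$ is unbounded for every $m\ge m_0+2$.
\end{remark}

\end{document}
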